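\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\d{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\at}{\mathrm{at}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

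\begin{document}

\title[Radial symmetry of rotating vortex measures]{Radial symmetry of stationary and uniformly rotating vortex measures for the 2D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite signed Radon measure $\omega$ be the vorticity of a weak solution of the planar Euler equation that rotates with constant angular velocity $\Omega$. We show that $\omega$ is radially symmetric as soon as $\omega-2\Omega$ has one sign. No regularity, boundedness, compact support or finite energy is assumed. In particular, every finite stationary vortex measure of one sign is radial. Such rigidity was known for vorticities in $C^1\cap L^1\cap L^\infty$, for multi-patches with Jordan boundaries, and for smooth positive vortex sheets. The proof rests on an inequality that bounds the isoperimetric deficit of the level sets of the Bernoulli function in a disc by the energy of the normal velocity on its boundary.
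\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equation in the plane, written for the vorticity:
\begin{equation}\label{euler}
\p_t\omega+\mathbf v\cdot\nabla\omega=0,\qquad \mathbf v=\nabla^\perp(\N*\omega),\qquad \N(x)=-\frac1{2\pi}\ln|x|,
\end{equation}
where $\nabla^\perp=(\p_2,-\p_1)$. It is globally well posed in $L^1\cap L^\infty$ by Yudovich's theorem \cite{Yud}. Delort \cite{Del} constructed global weak solutions for compactly supported measures of one sign with locally finite kinetic energy.

A profile $\omega$ rotates uniformly with angular velocity $\Omega$ if $\omega(e^{-i\Omega t}x)$ solves \eqref{euler}, and it is stationary if $\Omega=0$. In terms of the relative stream function, the condition reads
\begin{equation}\label{rot}
\Div(\omega\nabla^\perp u)=0,\qquad u=\N*\omega+\frac\Omega2|x|^2 .
\end{equation}
For measures, \eqref{rot} is understood in the symmetrized form of Delort and Schochet \cite{Del,Sch}. Given a vector field $\xi$, put
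\[
H_\xi(x,y)=\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^2}\quad(x\ne y),\qquad H_\xi(x,x)=\frac12\Div\xi(x).
\]

\begin{definition}\label{def}
A finite signed Radon measure $\omega$ on $\R^2$ is a \emph{uniformly rotating weak solution} with angular velocity $\Omega$ if
\[
\frac1{4\pi}\iint H_\xi\d\omega\d\omega=\Omega\int x\cdot\xi\d\omega
\]
for every divergence-free $\xi\in C_c^\infty(\R^2;\R^2)$.
\end{definition}

For $\omega\in L^1\cap L^{4/3}$ this is \eqref{rot} in the sense of distributions. For $\mathbf v\in L^2_\loc$ it is the usual weak form of the momentum equation. For sums of Dirac masses it describes relative equilibria of point vortices.

Radial measures are solutions for every $\Omega$, and we are interested in the converse. Fraenkel \cite{Fra} proved it for stationary simply connected patches, and Hmidi \cite{Hmi} treated certain rotating ones. G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} settled the case of patches with $\Omega\notin(0,1/2)$, and that of smooth, nonnegative, compactly supported vorticities with $\Omega\le0$. In \cite{GPSY2} they obtained the analogue for positive vortex sheets on finitely many smooth curves. Fan, Wang and Zhan \cite{FWZ} identified the condition
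\begin{equation}\label{range}
\Omega\le\tfrac12\inf\omega\quad\text{or}\quad\Omega\ge\tfrac12\sup\omega,
\end{equation}
which allows $\omega$ to change sign. They proved that it forces radial symmetry for $\omega\in C^2_c$ and for multi-patches bounded by finitely many Jordan curves, and asked whether the smoothness can be relaxed. Recently Fan, Wang, Xie and Zhan \cite{FWXZ} reached the class $C^1\cap L^1\cap L^\infty$. All these proofs use some regular family of streamlines or interfaces, which a general bounded vorticity need not have. This leaves the following question:

\smallskip
\emph{Does \eqref{range} force radial symmetry when nothing at all is assumed about the regularity of the vorticity?}
\smallskip

Our main result says that it does.

\begin{theorem}\label{main}
Let a finite signed Radon measure $\omega$ be a uniformly rotating weak solution with angular velocity $\Omega$. Suppose that the measure $\omega-2\Omega\,\mathrm dx$ is nonnegative or nonpositive. Then $\omega$ is radially symmetric about some point. If $\Omega\neq0$, it is radially symmetric about the origin.
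\end{theorem}

\begin{remark}
For functions the hypothesis is exactly \eqref{range}. The theorem thus covers all of $L^1$, hence the whole Yudovich class and patches on arbitrary measurable sets of finite area. It also covers rough vortex sheets, fractal measures, point vortices and their superpositions. It contains the main theorems of \cite{FWZ,FWXZ}. For the multi-patches of \cite{FWZ}, note that if $u=c$ on a Jordan curve with interior $V$, then $1_V\nabla u=\nabla(1_V(u-c))$ and $\nabla u=0$ a.e.\ on the curve. So $\omega\nabla u$ is a gradient, which is \eqref{rot}.
\end{remark}

\begin{remark}
The range of $\Omega$ cannot be enlarged, even for patches. Kirchhoff ellipses have arbitrarily small $\Omega>0$, and $m$-fold patches bifurcate from the disc at $\Omega=\frac{m-1}{2m}$ \cite{Bur,HMV}. Some restriction at infinity is needed as well, because of shear flows. We do not attempt to classify flows whose vorticity has infinite total mass.
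\end{remark}

Theorem \ref{main} comes from a local estimate. Let $u$ be superharmonic and $\mu=-\Delta u$. The product $\mu\nabla u$ is defined in Section \ref{s2}. We call $u$ \emph{steady} if $\mu\nabla u=\nabla\B$ for some distribution $\B$. The mollifications of $\B$ then converge almost everywhere to a function $F$, which we call the \emph{Bernoulli function}. Its sign is opposite to the one customary in fluid mechanics.

\begin{theorem}\label{disc}
Let $u$ be superharmonic and steady in $B_R$. For almost every $r\in(0,R)$, the sets $E_{s,r}=\{F>s\}\cap B_r$ satisfy
\[
\int_\R|E_{s,r}|^{1/2}\Big(\Per(E_{s,r})-2\sqrt{\pi|E_{s,r}|}\Big)\d s\le\frac{\sqrt\pi}4\,r\int_{\p B_r}u_\tau^2\d\HH,
\]
where $u_\tau$ is the tangential derivative of $u$.
\end{theorem}

We now describe the proof. The idea of playing the isoperimetric inequality against the Pohozaev identity is due to Lions \cite{Lio}; see also \cite{KP,Ser}. It was applied to the present problem in \cite{FWXZ}, where the Bernoulli function and the angular energy at infinity already appear. That work follows the components of the regular level sets of $u$. We use the level sets of $F$ instead. For a smooth solution and a nonincreasing function $\eta\ge0$, the relation $\nabla F=\mu\nabla u$ gives
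\begin{equation}\label{formal}
-\Div(\eta(F)\nabla u)=\mu\big(\eta+|\eta'||\nabla u|^2\big)\ge2|\nabla\zeta(F)|,\qquad\zeta'=\sqrt{-\eta\eta'}.
\end{equation}
The two ends of \eqref{formal} make sense for measures, and the main task is to prove the inequality between them. Regularization does this away from the points where the vorticity is concentrated strongly enough to compete with the velocity. At those points we use the blow-up method of Fonseca and M\"uller \cite{FM}. The blow-ups are controlled because $F+\frac12|\nabla u|^2$ is locally a Menger curvature potential of $\mu$, by the algebraic identity of Melnikov \cite{Mel}.

Section \ref{s2} collects preliminaries. Section \ref{s3} establishes \eqref{formal} for measures. Theorems \ref{disc} and \ref{main} are proved in Sections \ref{s4} and \ref{s5}.

\medskip
\noindent\textbf{Notations.}
\begin{itemize}
\item $B_r(z)$ is an open disc and $B_r=B_r(0)$. We write $|E|$ and $\Per(E)$ for area and perimeter, and $\HH$ for length. Integrals over circles are taken with respect to $\HH$.
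\item $\|\nu\|$ is the total variation of a measure, $\nu^{\at}$ its atomic part, and $\nu\res A$ its restriction to $A$.
\item $T_n(s)=\max\{-n,\min\{s,n\}\}$.
\item $\phi_\e$ is a smooth, radial, compactly supported mollifier.
\item If $\nu$ has unbounded support, $\N*\nu$ is defined with the kernel $\N(x-y)-\N(y)1_{\{|y|>1\}}$.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{The Bernoulli function}
Let $\nu$ be a finite signed measure and set
\[
G_\nu(z)=\int|y-z|^{-1}\d|\nu|(y).
\]
Since $|x|^{-1}$ lies in weak $L^2$, so does $G_\nu$. In particular, the sets $\{G_\nu>t\}$, $t>0$, have finite area, and $G_\nu$ is integrable on sets of finite area.

Suppose that locally $u=\N*\nu+w$ with $w$ smooth, and let $\mu=-\Delta u$. We define $\mu\nabla u$ as the distributional limit of $(\mu*\phi_\e)(\nabla u*\phi_\e)$. The terms containing $w$ clearly converge, and the remaining one converges to
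\begin{equation}\label{prod}
\ang{\nu\,\nabla\N*\nu,\xi}=-\frac1{4\pi}\iint H_\xi\d\nu\d\nu .
\end{equation}
Indeed, mollifying $H_\xi$ in both variables gives uniformly bounded kernels that tend to $H_\xi$ pointwise. On the diagonal this uses the radial symmetry of $\phi_\e$. For $u$ as in \eqref{rot} and $\psi=\N*\omega$ we obtain
\begin{equation}\label{prod2}
\mu=\omega-2\Omega,\qquad\mu\nabla u=\omega\nabla\psi+\Omega x\,\omega-2\Omega\nabla u .
\end{equation}
So Definition \ref{def} says exactly that $\mu\nabla u$ is a gradient.

Write $\xi[\varphi]=-\nabla\N*\varphi$, so that $\Div\xi[\varphi]=\varphi$. The distribution
\[
\ang{\B[\nu],\varphi}=\frac1{4\pi}\iint H_{\xi[\varphi]}\d\nu\d\nu
\]
satisfies $\Delta\B[\nu]=\Div(\nu\,\nabla\N*\nu)$.

Given points $z,x,y$ and $\e\ge0$, put
\[
a=x-z,\qquad b=y-z,\qquad\ang a=(\e^2+|a|^2)^{1/2}.
\]
Let $d=d(z;x,y)$ be the distance from $z$ to the line through $x$ and $y$, with the convention $d=|a|/\sqrt2$ if $x=y$. Then $d\le\min\{|a|,|b|\}$. From $d^2|a-b|^2=|a|^2|b|^2-(a\cdot b)^2$ one finds, for the field $\xi(x)=a/(2\pi\ang a^2)$,
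\begin{equation}\label{kernel}
\frac1{4\pi}H_\xi(x,y)=k_\e(z;x,y):=\frac{\e^2+2d^2-a\cdot b}{8\pi^2\ang a^2\ang b^2},\qquad|k_\e|\le\frac C{|a||b|}.
\end{equation}
For $\e=0$ this is Melnikov's identity, since $2d/(|a||b|)$ is the curvature of the circle through $x,y,z$. Note that $k_0$ vanishes when $x=y$. Define
\[
F[\nu](z)=\iint k_0(z;x,y)\d\nu(x)\d\nu(y),\qquad\text{so that}\quad|F[\nu]|\le CG_\nu^2 .
\]
The field $\xi=\xi[\phi_\e(\cdot-z)]$ equals $a/(2\pi|a|^2)$ for $|a|\ge C\e$. It satisfies $|\xi|\le C/\ang a$ and $|\nabla\xi|\le C/\ang a^2$, and hence $|H_\xi|\le C/(|a||b|)$. By dominated convergence,
\begin{equation}\label{ae}
\B[\nu]*\phi_\e(z)\to F[\nu](z)\qquad\text{whenever }G_\nu(z)<\infty .
\end{equation}

\begin{lemma}\label{local}
Let $u$ be superharmonic and steady near $\overline{B_R}$. There are a finite, compactly supported measure $\tilde\mu\ge0$ and a harmonic function $q$ such that, near $\overline{B_R}$,
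\[
u=\N*\tilde\mu+\mathrm{const},\qquad\B=\B[\tilde\mu]+q,\qquad F=F[\tilde\mu]+q .
\]
\end{lemma}

\begin{proof}
Take $R<R_1<R_2$ close to $R$. The function $u-\N*(\mu\res B_{R_2})$ is harmonic in $B_{R_2}$. In $B_{R_1}$ it is therefore, up to a constant, the potential of a smooth density on $\p B_{R_1}$. Adding a constant to this density changes its potential in $B_{R_1}$ by a constant, so we may take the density positive. Let $\tilde\mu$ be the sum of this layer and $\mu\res B_{R_2}$. Then $\B$ and $\B[\tilde\mu]$ have the same Laplacian in $B_{R_1}$, and \eqref{ae} gives the last formula.
\end{proof}

\subsection{Functions of bounded variation}
We use the following facts; see \cite[Chapters 2 and 3]{AFP} and \cite[Theorem 14.1]{Mag}. Let $f\in BV_\loc\cap L^\infty$ have jump set $J_f$, and let $\zeta$ be Lipschitz and nondecreasing.
\begin{itemize}
\item[(B1)] $|Df|$ vanishes on $\HH$-null sets, and on sets of finite length disjoint from $J_f$.
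\item[(B2)] $J_f$ is countably rectifiable. At $\HH$-a.e.\ point of $J_f$, the blow-ups of $f$ converge in $L^1_\loc$ to two distinct constants $f_\pm$ on the two sides of the approximate tangent line. Moreover $|D\zeta(f)|\res J_f=|\zeta(f_+)-\zeta(f_-)|\,\HH\res J_f$.
\item[(B3)] $|D\zeta(f)|=\int\zeta'(s)|D1_{\{f>s\}}|\d s$.
\item[(B4)] If $|E|<\infty$, then $\Per(E)\ge2\sqrt{\pi|E|}$, with equality only for discs, up to null sets.
\item[(B5)] If $\mu\ge0$ is finite and $\limsup_{r\to0}\mu(B_r(z))/r\ge c>0$ on a Borel set $W$, then $\HH(W)<\infty$.
\end{itemize}

\subsection{Some auxiliary lemmas}

\begin{lemma}\label{circles}
Let $\nu$ be a finite signed measure. For a.e.\ $r>0$,
\begin{equation}\label{good}
\int\big||y|-r\big|^{-1/2}\d|\nu|(y)<\infty,
\end{equation}
and for such $r$ we have $G_\nu\in L^2(\p B_r)$. Furthermore,
\[
\int_0^\infty\Big(r\int_{\p B_r}(\N*\nu)_\tau^2\Big)^{1/2}\frac{\mathrm dr}r\le\frac{\sqrt\pi}2\|\nu\| .
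\]
\end{lemma}

\begin{proof}
Fubini's theorem gives \eqref{good}. With $t=\min\{r/|y|,|y|/r\}$, Fourier expansion gives
\[
\int_{\p B_r}|\cdot-y|^{-2}=\frac{2\pi r}{|r^2-|y|^2|},\qquad r\int_{\p B_r}\N(\cdot-y)_\tau^2=\frac{t^2}{4\pi(1-t^2)} .
\]
Since $\int_0^\infty t(1-t^2)^{-1/2}\,\mathrm dr/r=\pi$, both claims follow from Minkowski's inequality.
\end{proof}

The function $F[\nu]$ need not be locally integrable. The next lemma, a variant of the classical $A$-integral theorem for conjugate functions, shows that truncation recovers its integral.

\begin{lemma}\label{trunc}
Let $\nu\ge0$ be a finite measure, $B$ a disc and $q\in L^1(B)$. Then
\[
\lim_{n\to\infty}\int_BT_n(F[\nu]+q)=\frac1{4\pi}\iint_{x\ne y}H_{\xi[1_B]}\d\nu\d\nu+\int_Bq .
\]
\end{lemma}

\begin{proof}
The field $\xi[1_B]$ is Lipschitz. Split $F[\nu]=F'+F''$, where $F'$ comes from the pairs with $|x-y|\ge t$ and $F''$ from $A_t=\{0<|x-y|<t\}$. Then $F'\in L^1(B)$, and by Fubini's theorem its integral over $B$ is $\frac1{4\pi}\iint_{|x-y|\ge t}H_{\xi[1_B]}\d\nu\d\nu$. By dominated convergence,
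\[
T_n(F'+F''+q)-T_nF''\to F'+q\quad\text{in }L^1(B).
\]
As $(\nu\otimes\nu)(A_t)\to0$ when $t\to0$, it suffices to show that
\begin{equation}\label{cz}
\Big|\int_BT_nF''\Big|\le C(\nu\otimes\nu)(A_t)\qquad\text{for all }n.
\end{equation}

Let $\mathbf e=(x-y)/|x-y|$ and consider the matrix-valued measure
\[
\Sigma=\frac1{4\pi}\iint_{A_t}\mathbf e\otimes\mathbf e\int_0^1\delta_{sx+(1-s)y}\d s\d\nu\d\nu .
\]
We have $H_\xi(x,y)=\int_0^1\mathbf e\cdot\nabla\xi(sx+(1-s)y)\mathbf e\d s$. So the proof of \eqref{ae} shows that $F''$ is the a.e.\ limit of $\mathcal R(\Sigma*\phi_\e)$, where $\mathcal R=\Delta^{-1}\Div\Div$.

Let $g\in L^1\cap L^2$ be a matrix field, and let $g=g_1+g_2$ be its Calder\'on--Zygmund decomposition at height $n$ \cite{Ste}. The standard estimates are
\[
\|g_1\|_1\le C\|g\|_1,\qquad\|\mathcal Rg_1\|_2^2\le Cn\|g\|_1,\qquad\int\min\{2n,|\mathcal Rg_2|\}\le C\|g\|_1.
\]
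Also $\int_B\mathcal Rg_1=\int\nabla\xi[1_B]:g_1$. Hence
\[
\Big|\int_BT_n\mathcal Rg\Big|\le\Big|\int_B\mathcal Rg_1\Big|+\frac1n\|\mathcal Rg_1\|_2^2+\int\min\{2n,|\mathcal Rg_2|\}\le C\|g\|_1 .
\]
Taking $g=\Sigma*\phi_\e$ and letting $\e\to0$ gives \eqref{cz}.
\end{proof}

\begin{lemma}[Pohozaev identity]\label{poho}
In the setting of Lemma \ref{local}, let $r<R$ satisfy \eqref{good} for $\tilde\mu$, and set $\alpha_r^2=\sum_{x\in B_r}\mu(\{x\})^2$. Then
\[
\lim_{n\to\infty}\Big(\int_{B_r}T_nF-\frac r2\int_{\p B_r}T_nF\Big)=\frac r4\int_{\p B_r}(u_r^2-u_\tau^2)-\frac{\alpha_r^2}{8\pi}.
\]
Here $F$ and $\nabla u$ are defined on $\p B_r$ by their integral formulas.
\end{lemma}

\begin{proof}
By scaling let $r=1$. We use complex notation and write $\N^x=\N(\cdot-x)$. We claim that for $x,y\notin\p B_1$,
\begin{equation}\label{pk}
\frac1{4\pi}H_{\xi[1_{B_1}]}(x,y)-\frac12\int_{\p B_1}k_0(\cdot\,;x,y)=\frac14\int_{\p B_1}(\N^x_r\N^y_r-\N^x_\tau\N^y_\tau).
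\end{equation}
The field $\xi[1_{B_1}]$ equals $x/2$ inside the disc and $1/(2\bar x)$ outside. For $x\ne y$,
\[
k_0=-\frac1{8\pi^2}\Real\Big[\frac{x-y}{\bar x-\bar y}\,\frac1{(z-x)(z-y)}\Big].
\]
The integrand on the right of \eqref{pk} is $\frac1{4\pi^2}\Real\frac{z^2}{(z-x)(z-y)}$. By residues, both sides of \eqref{pk} equal $\frac1{8\pi}$ if both points are inside and $0$ if both are outside, including when $x=y$. Both equal $\frac1{8\pi}\Real\frac x{x-y}$ if $|x|<1<|y|$.

Integrate \eqref{pk} against $\tilde\mu\otimes\tilde\mu$, which Lemma \ref{circles} permits, and apply Lemma \ref{trunc}. The diagonal omitted there accounts for $\alpha_r^2/8\pi$. The function $q$ drops out by the mean value property.
\end{proof}

\section{A differential inequality for the Bernoulli function}\label{s3}

Call $\eta:\R\to[0,\infty)$ \emph{admissible} if it is Lipschitz and nonincreasing, and $\eta'$ has compact support. Throughout, $\zeta$ denotes a primitive of $\sqrt{-\eta\eta'}$.

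\begin{proposition}\label{key}
Let $u$ be superharmonic and steady in a disc or in the plane. Then $T_nF\in BV_\loc$ for every $n$. For every admissible $\eta$,
\[
\Lambda[\eta]:=-\Div(\eta(F)\nabla u)-2|D\zeta(F)|-(\inf\eta)\,\mu^{\at}
\]
is a nonnegative measure.
\end{proposition}

The statement is local. By Lemma \ref{local} we may assume that $\mu\ge0$ is finite and compactly supported, that $u=\N*\mu$, and that $u$ is steady near the closure of a disc $B$, with $F=F[\mu]+q$ there. Fix $\delta\in(0,1/4]$. Constants $C$ do not depend on $\e$ or $\delta$, while $C_\delta$ may depend on $\delta$.

\subsection{Regularization}
We use the vortex blob kernel $\rho_\e(x)=\e^2/(\pi\ang x^4)$ of \cite{Kra}, for which $\xi[\rho_\e]=x/(2\pi\ang x^2)$. Set
\[
u_\e=u*\rho_\e,\quad\mu_\e=\mu*\rho_\e,\quad F_\e=\B[\mu]*\rho_\e+q,\quad I_m(z)=\int\ang a^{-m}\d\mu(x).
\]
Then
\[
\mu_\e=\frac{\e^2I_4}\pi,\qquad\nabla u_\e(z)=\frac1{2\pi}\int\frac a{\ang a^2}\d\mu(x),\qquad|\nabla u_\e|\le\frac C\e.
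\]
Define the continuous functions
\[
Q_\e(z)=\frac1{4\pi^2}\iint\frac{d^2}{\ang a^2\ang b^2}\d\mu\d\mu,
\]
and let $Q=\sup_{\e>0}Q_\e$. They increase as $\e$ decreases. By \eqref{kernel}, $F_\e\to F$ a.e.\ and
\begin{equation}\label{Q}
F_\e+\tfrac12|\nabla u_\e|^2\ge Q_\e+q,\qquad F+\tfrac12|\nabla u|^2=Q+q\quad\text{a.e.}
\end{equation}

\begin{lemma}\label{comm}
On $\overline B$ we have $|\nabla F_\e-\mu_\e\nabla u_\e|\le\dfrac{\e^2}{2\pi^2}I_2I_3+C\e^2$.
\end{lemma}

\begin{proof}
The distribution $Y=\mu\nabla u-\nabla\B[\mu]$ is smooth and decaying outside a compact set. Near $\overline B$ it equals the harmonic field $\nabla q$. Cut $\rho_\e$ off radially at a fixed small radius. The outer part is $O(\e^2\ang x^{-4})$ together with its derivatives, so the mean value property gives $Y*\rho_\e=\nabla q+O(\e^2)$ on $\overline B$. Thus $\nabla F_\e=(\mu\nabla u)*\rho_\e+O(\e^2)$.

Let $\mathbf e=(a-b)/|a-b|$; on the diagonal we average over all unit vectors $\mathbf e$. We have
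\[
\rho_\e(a)-\rho_\e(b)=-\frac{\e^2}\pi\,(a-b)\cdot(a+b)\,\frac{\ang a^2+\ang b^2}{\ang a^4\ang b^4}.
\]
By \eqref{prod} and the symmetry between $a$ and $b$,
\[
(\mu\nabla u)*\rho_\e-\mu_\e\nabla u_\e=\frac{\e^2}{2\pi^2}\iint\frac{(\mathbf e\cdot(a+b))\,\mathbf e-b}{\ang a^4\ang b^2}\d\mu\d\mu .
\]
Since $b-a$ is parallel to $\mathbf e$, the numerator equals $2(\mathbf e\cdot a)\mathbf e-a$, which has length $|a|$.
\end{proof}

\subsection{Removing the heavy discs}
Set
\[
\theta(z,r)=\frac{\mu(\overline{B_r(z)})}r,\qquad p(z,r)=\int\frac{r\d\mu(y)}{r^2+|y-z|^2},\qquad U_r=|\nabla u_r|,
\]
where $u_r=u*\rho_r$ in this subsection. For $0\le\e\le r$,
\begin{equation}\label{wind}
|\p_r\nabla u_r(z)|\le\frac{p(z,r)}r,\qquad\frac1{r^2}\int_{B_{15r}(z)}|\nabla u_\e|\le C\big(U_r(z)+p(z,r)\big).
\end{equation}
The first bound follows by differentiating the kernel. For the second, compare the kernels of $\nabla u_\e(x)$ and $\nabla u_r(z)$. Their difference is $O(r|y-z|^{-2})$ if $|y-z|\ge30r$. Otherwise the average of its modulus over $x\in B_{15r}(z)$ is $O(1/r)$.

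\begin{lemma}\label{cut}
There are a Borel set $W$ and Lipschitz functions $0\le\chi_\e\le1$ with the following properties.
\begin{itemize}
\item[(a)] $\chi_\e\to1$ in measure, and on $B\cap\{\chi_\e>0\}$,
\[
|\nabla F_\e-\mu_\e\nabla u_\e|\le\delta\mu_\e(1+U_\e)+C\e^{3/2}.
\]
\item[(b)] For $0\le\varphi\in C_c(B)$,
\[
\limsup_{\e\to0}\int\varphi\,(1+U_\e)|\nabla\chi_\e|\le C_\delta\int_W\varphi\d\mu.
\]
\item[(c)] For each $z\in W$ there are radii $r_j\to0$ with
\[
1+p(z,r_j)+r_j^{-2}\int_{B_{4r_j}(z)}|\nabla u|\le C_\delta\,\theta(z,r_j).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Call $B_r(z)$ \emph{heavy} if $1+U_r(z)+p(z,r)\le K\theta(z,r)$, where $K=C_\delta$ is chosen below. Let $O_t$ be the union of the discs $B_{2r}(z)$ over all heavy $B_r(z)$ with $r\le t$, and let $W=\bigcap_{t>0}O_t$. Tripling the radii and using \eqref{wind} gives (c).

By Lemma \ref{comm}, the inequality in (a) holds outside the compact set
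\[
Z_\e=\{z\in\overline B:\ I_2I_3\ge\delta I_4(1+U_\e)+\e^{-1/2}\}.
\]
We claim that each $z\in Z_\e$ is the center of a heavy disc of radius $r\in[\e,t_\e]$, where $t_\e\to0$ does not depend on $z$. We drop $z$ from the notation.

Put $r_*=I_3/I_4\ge\e$ and $J=\int_{\ang a>r_*/2}\ang a^{-2}\d\mu$. The region $\ang a\le r_*/2$ contributes at most $r_*I_4/2=I_3/2$ to $I_3$, so $I_3\le4J/r_*$. The same region contributes at most $r_*^2I_4/4\le J$ to $I_2$, so $I_2\le2J$. Consequently
\[
r_*I_2\le10\,p(r_*),\qquad\e^{-1/2}\le I_2I_3\le Cr_*^{-5}.
\]
In particular $r_*\le C\e^{1/10}$. Since $p(s)/s\le I_2$ for $s\ge\e$, \eqref{wind} gives $U_{r_*}\le U_\e+r_*I_2$. On $Z_\e$ we have $\delta(1+U_\e)\le r_*I_2$. Hence
\[
1+U_{r_*}\le C\delta^{-1}p(r_*).
\]

Now let $r\ge r_*$ maximize the upper semicontinuous function $s^{-1/2}\theta(s)$ on $[r_*,\infty)$. For $s\ge r_*$,
\[
p(s)=\int_0^\infty\frac{2st\,\mu(\overline{B_t(z)})}{(s^2+t^2)^2}\d t\le C(s/r)^{1/2}\theta(r).
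\]
With \eqref{wind}, this yields
\[
p(r)\le C\theta(r),\qquad U_r\le U_{r_*}+C\theta(r),\qquad1+U_{r_*}\le C\delta^{-1}(r_*/r)^{1/2}\theta(r).
\]
So $B_r(z)$ is heavy for $K=C/\delta$. The last inequality also gives $r^{3/2}\le C_\delta r_*^{1/2}$, and the claim follows.

By compactness and Vitali's lemma, there are finitely many such discs $B_{r_i}(z_i)$, with disjoint closures, whose closed triples cover $Z_\e$. Put
\[
\chi_\e(x)=\min_i\min\{1,(|x-z_i|/r_i-3)_+\},
\]
or $\chi_\e=1$ if $Z_\e$ is empty. Heaviness gives $\sum r_i\le K\|\mu\|$, so $\sum r_i^2\to0$. This proves (a). By \eqref{wind} and heaviness,
\[
\int\varphi\,(1+U_\e)|\nabla\chi_\e|\le CK\sum_i\mu(\overline{B_{r_i}(z_i)})\sup_{B_{4r_i}(z_i)}\varphi\le CK\int_{O_{t_\e}}\varphi\d\mu+o(1),
\]
and (b) follows.
\end{proof}

\begin{lemma}\label{first}
For every $n$ we have $T_nF\in BV_\loc(B)$, and the measure $(1+\sqrt Q)|DT_nF|$ is locally finite in $B$. For admissible $\eta$, the distribution $\Theta=-\Div(\eta(F)\nabla u)$ is a measure in $B$, and
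\begin{equation}\label{almost}
\Theta\ge2(1-3\delta)|D\zeta(F)|-C\delta\mu-C_\delta\,\mu\res W .
\end{equation}
\end{lemma}

\begin{proof}
Evaluating $\eta,\eta',\zeta$ at $F_\e$, put
\[
S=\chi_\e\mu_\e(\eta+|\eta'|U_\e^2),\qquad\mathcal E=C\big(\delta\mu_\e+(1+U_\e)|\nabla\chi_\e|+\e^{1/2}\big).
\]
Where $\chi_\e>0$, Lemma \ref{cut}(a) gives
\begin{align*}
\nabla F_\e\cdot\nabla u_\e&\ge\mu_\e\big((1-2\delta)U_\e^2-\delta\big)-C\e^{1/2},\\
|\nabla F_\e|&\le\mu_\e\big((1+\delta)U_\e+\delta\big)+C\e^{3/2}.
\end{align*}
Since $2\zeta'U_\e\le\eta+|\eta'|U_\e^2$, we obtain
\begin{equation}\label{two}
-\Div(\chi_\e\eta\nabla u_\e)\ge(1-2\delta)S-\mathcal E,\qquad2|\nabla(\chi_\e\zeta)|\le(1+\delta)S+\mathcal E .
\end{equation}
As $\e\to0$, we have $\chi_\e\eta(F_\e)\nabla u_\e\to\eta(F)\nabla u$ and $\chi_\e\zeta(F_\e)\to\zeta(F)$ in $L^1(B)$. Lower semicontinuity and Lemma \ref{cut}(b) give \eqref{almost}. In particular $\Theta$ is a measure.

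Next take $\delta=1/4$ and $\eta=n-T_n$. Testing the first inequality in \eqref{two} with a cutoff function shows that $S$ is bounded in $L^1_\loc(B)$. The same is then true of
\[
(1+U_\e)|\nabla(\chi_\e\eta(F_\e))|\le C(S+\mu_\e+\mathcal E).
\]
This gradient vanishes a.e.\ on $\{F_\e\ge n\}$. On $\{F_\e<n\}$, \eqref{Q} gives $\sqrt{Q_t}\le C(1+U_\e)$ for $t\ge\e$. Hence $(1+\sqrt{Q_t})|DT_nF|$ is locally finite, uniformly in $t$. Let $t\to0$.
\end{proof}

\subsection{Blow-up at the remaining points}

\begin{lemma}\label{blow}
For $\mu$-a.e.\ $z\in W\cap B$,
\[
\frac{\mathrm d\Theta}{\mathrm d\mu}(z)\ge2\,\frac{\mathrm d|D\zeta(F)|}{\mathrm d\mu}(z).
\]
\end{lemma}

\begin{proof}
Choose $n$ such that $\eta'$ is supported in $[-n,n]$. Put $f=T_nF$ and $\lambda=(1+\sqrt Q)|Df|$. By Besicovitch's differentiation theorem, we may assume that $\Theta$, $|D\zeta(f)|$ and $\lambda$ have finite derivatives with respect to $\mu$ at $z$. Writing $\kappa$ for the first of these, we may also assume that $|\Theta-\kappa\mu|(B_r(z))=o(\mu(B_r(z)))$.

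Take $r_j$ from Lemma \ref{cut}(c), let $\theta_j=\theta(z,r_j)$, and set
\[
\nu_j(A)=\frac{\mu(z+r_jA)}{r_j\theta_j},\qquad V_j(x)=\frac{\nabla u(z+r_jx)}{\theta_j},\qquad f_j(x)=f(z+r_jx).
\]
Then $-\Div V_j=\nu_j$ and $\nu_j(\overline{B_1})=1$. The quantities $\theta_j^{-1}$, $\int_{B_4}|V_j|$ and $\int(1+|y|^2)^{-1}\d\nu_j$ are bounded. Passing to a subsequence, we have
\[
\theta_j\to\theta_\infty\in(0,\infty],\qquad\nu_j\rightharpoonup\nu,\qquad V_j\to V\ \text{ in }L^1(B_3).
\]
Here $\nu(B_2)>0$, and $V$ is a gradient with $-\Div V=\nu$.

\smallskip
\emph{Step 1. There is a line $L$ such that, along a subsequence, $f_j$ converges in $L^1(B_2)$ to a function $f_\infty$ taking constant values $f_\pm$ on the two sides of $L$.}

\textbf{Case 1}: $\mathrm d\lambda/\mathrm d\mu(z)=0$. The function
\[
x\mapsto\iint_{\overline{B_1}\times\overline{B_1}}d(x;y,y')^2\d\nu_j\d\nu_j
\]
is a nonnegative quadratic polynomial with Laplacian $2$. It is therefore at least $\frac12\dist(x,L_j)^2$ for some line $L_j$. Since $Q\ge Q_{r_j}$, we get
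\[
\sqrt{Q(z+r_jx)}\ge c\,\theta_j\dist(x,L_j)\qquad(x\in B_2).
\]
As $\lambda(B_{2r_j}(z))=o(r_j\theta_j)$, it follows that $\int_{B_2}\dist(x,L_j)\d|Df_j|\to0$. Along a subsequence the lines converge or leave every bounded set. Poincar\'e's inequality gives the claim.

In this case $\mathrm d|D\zeta(f)|/\mathrm d\mu(z)=0$, so we only have to show that $\kappa\ge0$.

\textbf{Case 2}: $\mathrm d\lambda/\mathrm d\mu(z)>0$. On the set $W_1$ of such points of $W$, the measure $\mu$ is absolutely continuous with respect to $|Df|$. By (B5), $W$ has finite length. So by (B1), $\mu\res W_1$ is absolutely continuous with respect to $\HH\res J_f$.

Let $\gamma_0$ be its density at $z$. After discarding a $\mu$-null set, (B2) gives the claim, with $f_+>f_-$. Moreover $0<\gamma_0<\infty$, $\theta_\infty=2\gamma_0$, and
\begin{equation}\label{case2}
\nu=\frac{\gamma_0}{\theta_\infty}\,\HH\res L,\qquad\frac{\mathrm d|D\zeta(f)|}{\mathrm d\mu}(z)=\frac{\zeta(f_+)-\zeta(f_-)}{\gamma_0}.
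\end{equation}

\smallskip
\emph{Step 2. Reduction to a flat sheet.} In both cases,
\begin{equation}\label{lim}
-\Div(\eta(f_\infty)V)=\kappa\nu\quad\text{in }B_2 .
\end{equation}
If $f_\infty$ is constant in $B_2$, or if $\nu(B_2\setminus L)>0$, then $\kappa$ is a value of $\eta$, so $\kappa\ge0$. This can only happen in Case 1, which is then finished.

Otherwise choose coordinates in which $L=\{x_2=0\}$ and the larger value $f_+$ is taken for $x_2>0$. We keep the name $B_2$ for the disc. Write $V=\nabla\N*(\nu\res B_2)+\nabla h$ with $h$ harmonic in $B_2$, and put
\[
w=\p_2h|_L,\qquad\eta_\pm=\eta(f_\pm),\qquad\bar\eta=\tfrac12(\eta_++\eta_-).
\]
For $y\in L$, the field $\operatorname{sgn}(x_2)\nabla\N(x-y)$ is divergence-free. So \eqref{lim} becomes
\begin{equation}\label{flat}
\kappa\nu=\bar\eta\,\nu+(\eta_--\eta_+)\,w\,\HH\res L .
\end{equation}
In Case 1 we may assume that $\kappa<0$, and then $\kappa\ne\bar\eta$. In both cases, therefore, $\nu=\gamma\,\HH\res L$ in $B_2$ with $\gamma$ smooth. Fix $x^0\in L\cap B_2$ with $\gamma(x^0)>0$.

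\smallskip
\emph{Step 3. At $x^0$ we have}
\begin{equation}\label{jump}
w\gamma\ge(f_+-f_-)/\theta_\infty^2 .
\end{equation}
The point is that the pressure $Q$ does not jump across a sheet. Write
\[
P_j(x)=\frac{Q(z+r_jx)}{\theta_j^2}=\frac1{4\pi^2}\iint\mathsf c(x)^2\d\nu_j(y)\d\nu_j(y'),\qquad\mathsf c(x)=\frac{d(x;y,y')}{|x-y||x-y'|}.
\]
Note that $\mathsf c(x)\le1/\max\{|x-y|,|x-y'|\}$.

Fix a disc $D\Subset B_2$ centered at $x^0$. Split $\nu_j=\nu_j^1+\nu_j^2+\nu_j^3$ into its restrictions to $D\cap\{|y_2|\le s_j\}$, to the rest of $D$, and to $\R^2\setminus D$. Here $s_j\to0$ so slowly that $\|\nu_j^2\|\to0$. Along a subsequence, $G_{\nu_j^2}\to0$, $V_j\to V$ and $f_j\to f_\infty$ almost everywhere in $B_2$.

Let $x$ be close to $x^0$ with $x_2>0$, and let $\bar x$ be its mirror image in $L$. Assume that these convergences, and the rescaled identities \eqref{Q}, hold at both points. We estimate $\iint|\mathsf c(x)-\mathsf c(\bar x)|^2\d\nu_j\d\nu_j$ in three parts.
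\begin{itemize}
\item The terms involving $\nu_j^2$ tend to zero. Indeed, the integral of $\mathsf c(x)^2$ over them is at most
\[
G_{\nu_j^2}(x)^2+2\|\nu_j^2\|\int|x-y|^{-2}\d(\nu_j^1+\nu_j^3),
\]
and likewise at $\bar x$.
\item The term $\nu_j^1\otimes\nu_j^1$ tends to zero. Its integrand is bounded, is continuous off the diagonal and vanishes on $L\times L$, and $\nu$ has no atoms in $B_2$.
\item In the remaining terms, the distances of $y$ and of $y'$ from $x$ and from $\bar x$ are comparable. Since $d$ is $1$-Lipschitz in $x$, we get $|\mathsf c(x)-\mathsf c(\bar x)|\le Cx_2/(|x-y||x-y'|)$. For large $j$,
\[
\int|x-y|^{-2}\d\nu_j^1\le C/x_2,\qquad\int|x-y|^{-2}\d\nu_j^3\le C.
\]
So these terms contribute at most $Cx_2$.
\end{itemize}
By Minkowski's inequality, $\limsup_j|\sqrt{P_j(x)}-\sqrt{P_j(\bar x)}|\le C\sqrt{x_2}$.

Since $f_-<n$, we have $F(z+r_j\bar x)\le f_j(\bar x)<n$ for large $j$. The field $V$ is bounded near $x^0$, so \eqref{Q} gives $P_j(\bar x)\le C$ for large $j$, with $C$ independent of $x$. Since $f_+>-n$, we also have $F(z+r_jx)\ge f_j(x)$ for large $j$. Subtracting \eqref{Q} at the two points, we find
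\[
\frac{f_+-f_-}{\theta_\infty^2}\le\frac12\big(|V(\bar x)|^2-|V(x)|^2\big)+C\sqrt{x_2}.
\]
Let $x\to x^0$. By the jump relations for a smooth single layer, the tangential component of $V$ is continuous, while its normal component tends to $w\mp\gamma/2$ on $\{\pm x_2>0\}$. This gives \eqref{jump}.

\smallskip
\emph{Step 4. Conclusion.} By \eqref{flat} and \eqref{jump},
\[
\kappa=\bar\eta+(\eta_--\eta_+)\frac w\gamma\ge\bar\eta+\frac{(\eta_--\eta_+)(f_+-f_-)}{\gamma^2\theta_\infty^2}\ge0 .
\]
This finishes Case 1. In Case 2 we have $\gamma\theta_\infty=\gamma_0$, and $\bar\eta(\eta_--\eta_+)=\int_{f_-}^{f_+}(\zeta')^2$. The arithmetic--geometric mean and Cauchy--Schwarz inequalities give
\[
\kappa\ge\frac2{\gamma_0}\Big((f_+-f_-)\int_{f_-}^{f_+}(\zeta')^2\Big)^{1/2}\ge\frac{2(\zeta(f_+)-\zeta(f_-))}{\gamma_0}.
\]
In view of \eqref{case2}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
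By \eqref{almost}, the negative part of $\Theta-2(1-3\delta)|D\zeta(F)|+C\delta\mu$ is absolutely continuous with respect to $\mu\res W$. By Lemma \ref{blow} it vanishes. Letting $\delta\to0$ gives $\Theta\ge2|D\zeta(F)|$.

Applied to $\eta-\inf\eta$, this inequality also gives $\Theta\ge(\inf\eta)\mu$. Since $|D\zeta(F)|$ has no atoms, the two bounds combine to $\Lambda[\eta]\ge0$.
\end{proof}

\section{The isoperimetric deficit in a disc}\label{s4}

In this section we prove Theorem \ref{disc}. Apply Lemma \ref{local} on a sequence of discs exhausting $B_R$. Call $r$ \emph{good} if it satisfies \eqref{good} for the resulting measures, and is a Lebesgue point of the $L^1(\mathbb S^1)$-valued maps $r\mapsto\nabla u(r\,\cdot)$ and $r\mapsto T_nF(r\,\cdot)$, $n\in\mathbb N$. Almost every $r$ is good. For such $r$, the restriction of $T_nF$ to $\p B_r$ is its trace, and the divergence theorem holds for $\eta(F)\nabla u$ on $B_r$ for every admissible $\eta$.

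Fix a good $r$. Define $\varrho(s)$ and $\ell(s)$ by
\[
\pi\varrho(s)^2=|E_{s,r}|,\qquad\ell(s)=\HH(\{F>s\}\cap\p B_r).
\]
For $n\in\mathbb N$ and $\eta_0>\alpha_r$ we choose the admissible function
\begin{equation}\label{eta}
\eta(s)=\Big(\eta_0^2+8\pi^2\int_{T_n(s)}^n\varrho^2\Big)^{1/2}.
\end{equation}
Then $\inf\eta=\eta_0$ and $\zeta'=2\pi\varrho$ on $(-n,n)$.

Applying (B3) to $(\zeta(F)-\zeta(-n))1_{B_r}$, we get
\[
|D\zeta(F)|(B_r)=\int_{-n}^n2\pi\varrho\,\big(\Per(E_{s,r})-\ell\big)\d s .
\]
On the other hand,
\[
-\int_{\p B_r}\eta(F)u_r\le\pi r\int_{\p B_r}u_r^2+\frac1{4\pi r}\int_{\p B_r}\eta(F)^2,
\]
and by \eqref{eta},
\[
\frac1{4\pi r}\int_{\p B_r}\eta(F)^2=\frac{\eta_0^2}2+\frac{2\pi}r\int_{-n}^n\varrho^2(2\pi r-\ell)\d s .
\]
We insert these three formulas in the definition of $\Lambda[\eta](B_r)$ and use $2\varrho-\varrho^2/r\le r$. With
\[
\mathcal D_n=\int_{-n}^n4\pi\varrho\,\big(\Per(E_{s,r})-2\pi\varrho\big)\d s\ge0,
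\]
the result is
\[
\Lambda[\eta](B_r)+\mathcal D_n\le\pi r\int_{\p B_r}u_r^2+\frac{\eta_0^2}2-\eta_0\,\mu^{\at}(B_r)-\int_{-n}^n(4\pi^2\varrho^2-2\pi r\ell)\d s .
\]
The last integral equals $4\pi\big(\int_{B_r}T_nF-\frac r2\int_{\p B_r}T_nF\big)$. By Lemma \ref{poho}, as $n\to\infty$ and $\eta_0\downarrow\alpha_r$, the right-hand side tends to
\[
\pi r\int_{\p B_r}u_\tau^2+\alpha_r^2-\alpha_r\mu^{\at}(B_r).
\]
Since $\mu^{\at}(B_r)\ge\alpha_r$, we conclude that
\begin{equation}\label{deficit}
\limsup_{n\to\infty,\ \eta_0\downarrow\alpha_r}\big(\Lambda[\eta](B_r)+\mathcal D_n\big)\le\pi r\int_{\p B_r}u_\tau^2 .
\end{equation}
As $\Lambda[\eta]\ge0$, Theorem \ref{disc} follows. \qed

\section{Radial symmetry of uniformly rotating weak solutions}\label{s5}

We now prove Theorem \ref{main}, treating the two signs in turn.

\subsection{The case $\omega\ge2\Omega$}
Since $\omega$ is finite, we have $\Omega\le0$. By \eqref{prod2}, $u$ is superharmonic and steady in $\R^2$. Write
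\[
E_s=\{F>s\},\qquad\alpha^2=\sum_x\mu(\{x\})^2,\qquad s_+=\operatorname{ess\,sup}F.
\]
Put $s_-=0$ if $\Omega=0$, and $s_-=-\infty$ if $\Omega<0$.

\smallskip
\emph{Step 1. After adding a constant to $F$, we have $F\ge s_-$, and $|E_s|<\infty$ for $s>s_-$.}

Since $\Delta(x\cdot\nabla\psi)=-\Div(x\omega)$, \eqref{prod2} shows that
\[
q=\B-\B[\omega]+\Omega\,x\cdot\nabla\psi+2\Omega u
\]
is harmonic in $\R^2$. Its gradient is
\[
\nabla q=\omega\nabla\psi+\Omega x\,\omega-\nabla\B[\omega]+\Omega\nabla(x\cdot\nabla\psi).
\]
At a fixed point, the convolution of each term with $\phi_R$ is $O(1/R)$ as $R\to\infty$. By the mean value property $q$ is constant, and we normalize it to be zero. Then
\[
F=F[\omega]-\Omega\,x\cdot\nabla\psi-2\Omega\psi-\Omega^2|x|^2 .
\]
Recall that $|F[\omega]|\le CG_\omega^2$ and $|\nabla\psi|\le G_\omega$. Also $|\psi|$ is bounded by $C\ln(2+|x|)$ plus an integrable function. If $\Omega<0$, it follows that $F\le-\Omega^2|x|^2+C(1+|x|)$ outside a set of finite area, which proves the claim.

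If $\Omega=0$, then $\{|F|>t\}$ has finite area for each $t>0$. Take $\eta(s)=\min\{t,(-t-s)_+\}$. The field $\eta(F)\nabla u$ is integrable on $\R^2$, so its divergence, being a measure of one sign, vanishes. By Proposition \ref{key}, $\zeta(F)$ is constant. This forces $F\ge-t$, and $t>0$ was arbitrary.

\smallskip
\emph{Step 2. The sets $E_s$, $s_-<s<s_+$, are discs.}

On circles centered at the origin we have $u_\tau=\psi_\tau$. By Lemma \ref{circles} there are good radii $r_k\to\infty$ with
\begin{equation}\label{rk}
r_k\int_{\p B_{r_k}}u_\tau^2\to0 .
\end{equation}
Theorem \ref{disc}, Fatou's lemma and the lower semicontinuity of perimeter give $\Per(E_s)\le2\sqrt{\pi|E_s|}$ for a.e.\ $s\in(s_-,s_+)$. By (B4), these sets are discs up to null sets.

Since $E_s=\bigcup_{s'>s}E_{s'}$, we may identify $E_s$ with an open disc $B_{\varrho(s)}(z_s)$ for every $s\in(s_-,s_+)$. The discs are nested, and $\varrho(s)$ and $z_s$ are right-continuous. If $\Omega<0$, they exhaust the plane. In all cases $F$ is locally bounded below, so it is locally integrable by Lemmas \ref{local} and \ref{trunc}. We may therefore define
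\[
\eta_*(s)=\Big(\alpha^2+8\pi^2\int_s^{s_+}\varrho^2\Big)^{1/2},\qquad s_-<s<s_+ .
\]

If $\Omega=0$, apply Lemma \ref{trunc} to $\omega$ on $B_r$ and let $r\to\infty$. The kernel $H_{\xi[1_{B_r}]}$ is uniformly bounded and equals $1/2$ on $B_r\times B_r$. Hence
\begin{equation}\label{mass}
\alpha^2+8\pi\int_{\R^2}F=\|\omega\|^2 .
\end{equation}
If $F\equiv0$, this says that $\omega$ is a multiple of a Dirac mass, and we are done. So we assume from now on that $s_-<s_+$. When $\Omega=0$, \eqref{mass} then reads $\eta_*(0+)=\|\omega\|$.

\smallskip
\emph{Step 3. The vorticity is a superposition of uniform circles.}

Let $\sigma_s$ be the uniform probability measure on $\p E_s$. By \eqref{deficit} and \eqref{rk}, we can choose functions $\eta_k$ of the form \eqref{eta}, with $r=r_k$, $n=n_k\to\infty$ and $\eta_0\to\alpha$, such that $\Lambda[\eta_k](B_{r_k})\to0$. For each $t\in(s_-,s_+)$, the disc $E_t$ eventually lies in $B_{r_k}$, and $\eta_k\to\eta_*$ uniformly on $[t,s_+)$.

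We now vary $\eta_k$. Let $\beta$ be either the constant $1$, or
\[
\beta(s)=\min\Big\{1,\frac{(s-t)_+}{t'-t}\Big\}\qquad\text{with }s_-<t<t'<s_+ .
\]
On $[t,t']$ the derivative $|\eta_k'|=4\pi^2\varrho^2/\eta_k$ is bounded below for large $k$. So $\eta_k+\kappa\beta$ is admissible for all small $\kappa>0$, uniformly in large $k$.

We have $\Lambda[\eta_k+\kappa\beta]-\Lambda[\eta_k]\ge-\Lambda[\eta_k]$. Write out the left-hand side with (B3), divide by $\kappa$, and let $k\to\infty$. This gives
\[
-\Div(\beta(F)\nabla u)\ge\mu^{\at}+\int_{s_-}^{s_+}\frac{8\pi^2\varrho^2}\kappa\Big[\sqrt{\big(1+\tfrac{\kappa\beta}{\eta_*}\big)\big(1+\tfrac{\kappa\beta'}{\eta_*'}\big)}-1\Big]\sigma_s\d s .
\]
Here we use bounded convergence on $[t,t']$ and Fatou's lemma at the other levels, where the integrand is nonnegative. Let $\kappa\to0$ in the same way. Since $4\pi^2\varrho^2=-\eta_*\eta_*'$, we obtain
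\begin{equation}\label{var}
-\Div(\beta(F)\nabla u)\ge\mu^{\at}-\int_{s_-}^{s_+}(\beta\eta_*)'\,\sigma_s\d s .
\end{equation}

For the second choice of $\beta$, the field $\beta(F)\nabla u$ has compact support, so the left-hand side has total mass zero. The right-hand side has total mass $\|\mu^{\at}\|-\alpha\ge0$. Thus equality holds in \eqref{var}, and $\|\mu^{\at}\|=\alpha$. The latter means that $\mu^{\at}=\alpha\delta_{x_*}$ for a single point $x_*$. Letting $t'\downarrow t$, we find
\begin{equation}\label{N}
-\Div(1_{E_t}\nabla u)=\mu_t-\eta_*(t)\sigma_t,\qquad\mu_t:=\alpha\delta_{x_*}+\int_t^{s_+}|\eta_*'|\,\sigma_s\d s .
\end{equation}
In particular $\mu_t$ has mass $\eta_*(t)$, is supported in $\overline{E_t}$, and equals $\mu$ in $E_t$.

The choice $\beta\equiv1$ in \eqref{var} gives $\mu\ge\mu_t$. It follows that $\mu_t\uparrow\mu$ as $t\downarrow s_-$. For $\Omega<0$ this is because the discs exhaust the plane, and for $\Omega=0$ it is because of \eqref{mass}.

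\smallskip
\emph{Step 4. The circles are concentric.}

A uniform circle creates no field in its interior. So the fields $\nabla u-\nabla\N*\mu_t$ on the discs $E_t$ are restrictions of a single field $X$. If $\Omega=0$, then $X=0$.

If $\Omega<0$, put $\omega_t=\mu_t+2\Omega1_{E_t}$. This measure equals $\omega$ in $E_t$, lies between $0$ and $\omega$ on $\p E_t$, and vanishes elsewhere. Since $\nabla\N*1_{E_t}=-\frac12(x-z_t)$ on $\overline{E_t}$,
\[
X=\nabla\N*(\omega-\omega_t)+\Omega z_t\quad\text{in }E_t .
\]
The first term tends to zero locally uniformly as $t\to-\infty$. Hence $X$ is the constant $\lim_{t\to-\infty}\Omega z_t$.

Let $m_t=\int(x-z_t)\d\mu_t$. Testing \eqref{N} with the coordinate functions gives $\int_{E_t}\nabla u=m_t$. By Fubini's theorem, $\int_{E_t}\nabla\N*\mu_t=\frac12m_t$. Therefore
\[
m_t=2\pi\varrho(t)^2X .
\]
If $\Omega<0$, then $|m_t|=|\int(x-z_t)\d\omega_t|\le\varrho(t)\|\omega\|$ and $\varrho(t)\to\infty$, so $X=0$ in this case too. Thus $m_t=0$ for all $t$, that is,
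\[
\alpha x_*+\int_t^{s_+}|\eta_*'(s)|\,z_s\d s=\eta_*(t)\,z_t .
\]
This identity shows that $z_t$ is locally Lipschitz in $t$. Differentiating it gives $\eta_*(t)z_t'=0$. So $z_t$ is a constant $z_*$, and then $\alpha(x_*-z_*)=0$.

Every $\mu_t$ is now radial about $z_*$. The same is therefore true of $\mu$ and of $\omega$. If $\Omega<0$, then $\Omega z_*=X=0$, so $z_*$ is the origin.

\subsection{The case $\omega\le2\Omega$}
Definition \ref{def} is unchanged when $(\omega,\Omega)$ is replaced by $(-\omega,-\Omega)$, and the new pair falls under the previous case. This completes the proof of Theorem \ref{main}. \qed

\end{document}
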